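# Finite generation and associated varieties of coset vertex algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a simple, strongly finitely generated vertex operator algebra of CFT type, and let $V$ be the commutant of a strongly rational subalgebra. We prove that $V$ is strongly finitely generated and that the map of associated varieties $X_A\to X_V$ is finite and bijective. In particular, $C_2$-cofiniteness and the quasi-lisse property pass from $A$ to $V$. Combined with a theorem of McRae, this proves the coset rationality conjecture.

## 1. Introduction

For a vertex operator algebra (VOA) $B$ of CFT type, let $R_B=B/C_2(B)$ be Zhu's Poisson algebra. Its reduced spectrum $X_B$ is the *associated variety*. The algebra $B$ is strongly finitely generated exactly when $R_B$ is finitely generated [Li]. In that case $B$ is $C_2$-cofinite exactly when $X_B$ is a point, and it is called *quasi-lisse* if $X_B$ has finitely many symplectic leaves. *Strongly rational* means simple, of CFT type, self-contragredient, $C_2$-cofinite and rational.

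Throughout the paper:

- $A$ is a simple, strongly finitely generated VOA of CFT type.
- $U\subseteq A$ is a vertex subalgebra that is strongly rational for a conformal vector $\omega^U\in A_2$ with $L_1\omega^U=0$.
- $V=C_A(U)$ is the commutant, or *coset*. It is a VOA of CFT type with conformal vector $\omega-\omega^U$ [FZ].

**Theorem 1.1.** *The coset $V$ is simple and strongly finitely generated. The Poisson morphism $X_A\to X_V$ is finite and bijective.*

**Corollary 1.2.**

1. *$V$ is $C_2$-cofinite if and only if $A$ is.*
2. *$V$ is quasi-lisse if and only if $A$ is.*
3. *If $A$ is strongly rational, so is $V$.*

Theorem 1.1 solves Hilbert's finite generation problem for cosets of strongly rational subalgebras. It also gives the dominance conjectured by Arakawa, van Ekeren and Moreau [AvEM, Conjecture 1.2] for the extensions $U\otimes V\subseteq A$. We do not assume that $A$ is rational, self-contragredient or unitary.

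For example, part 3 shows that the commutant of $L_{k+l}(\mathfrak g)$ in $L_k(\mathfrak g)\otimes L_l(\mathfrak g)$ is strongly rational for every simple $\mathfrak g$ and all positive integers $k,l$.

### Previous results

To my knowledge, these finiteness properties were known only for special families of cosets.

- Creutzig and Linshaw [CL] proved strong finite generation for large classes of affine cosets at generic level.
- $C_2$-cofiniteness was known for parafermion algebras [ALY], and more generally when $U$ is a lattice VOA [CKLR], using Miyamoto's orbifold theorem [M2]. It was also known for cosets that can be identified explicitly, as in [ACL, Lin].
- McRae [McR, Main Theorem 5] proved that if $A$ is strongly rational and $U=C_A(V)$, then $V$ is strongly rational *provided that it is $C_2$-cofinite*. That paper leaves this hypothesis open, and does not treat finite generation or associated varieties of cosets.
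- Riesen [R] recently proved the analogue of Theorem 1.1 for fixed points of finite groups. His proof uses constant-coefficient differential equations for rational correlation functions. Coset correlation functions have non-abelian monodromy in general, so that argument does not apply to them.

### The method

McRae's rigidity proof [McR, §5], following Moore–Seiberg and Huang, inserts a module and its dual into a correlation function and compares two degenerations. In one the pair is evaluated. In the other it is regrouped as in the zigzag identity. There $C_2$-cofiniteness is the input and rigidity is the output.

Our argument also compares two degenerations, with rigidity as an input. Rigidity for $U$ lets us cut every internal line of a coset correlation function by inserting a dual pair. In one degeneration the pairs annihilate and return the original function. In the other, all fields regroup into vectors of $V$, and a functional on $(R_V)_n$ then forces a zero of order $n$. The Schwarz lemma gains a factor $\kappa^n$ with $\kappa<1$. Sections 5–7 show that all other steps lose only $e^{o(n)}$.

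Auxiliary pairs also appear in [R]. Proposition 6.2 is a quantitative relative of the spanning theorem of [GN], and Lemma 6.3 is a quantitative Schwartz–Zippel lemma with multiplicities. Extrapolation by the Schwarz lemma is a standard device in transcendence theory.

## 2. Background

We write $Y(a,x)=\sum a_{(r)}x^{-r-1}$, and $|a|$ for the weight of $a$. Put
$$a_+(x)=\sum_{l\ge1}a_{(-l)}x^{l-1},\qquad a_+^{[l]}=\frac{\partial^{l-1}a_+}{(l-1)!}.$$
For a graded module $M$, let $\overline M$ be the product of its homogeneous pieces, and let $\pi_d$ be the projection to degree $d$. For distinct points $z_j$, put
$$G_z(b_1,\dots,b_k)=Y(b_1,z_1)\cdots Y(b_k,z_k)\mathbf 1\in\overline A,$$
continued as a rational function in each weight.

### 2.1. Modules for $U$

The finite-length ordinary $U$-modules form a fusion category $(\mathcal C,\boxtimes)$ with unit $U$ [H2]. We suppress its associativity and unit constraints. Every weak $U$-module is a direct sum of the simple objects $U_0=U,U_1,\dots$ [ABD]. Their lowest weights $\Delta_i$ are rational [DLM]. Fix $D\ge 1$ with all $D\Delta_i\in\mathbb Z$. A vector in $U_i$ of weight $\Delta_i+d$ has *degree* $d$.

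**(U1)** Let $u[k]$ be the mode of $u\in U$ that lowers degree by $k$. There are a monic polynomial $Q$, finitely many $u^\alpha,\tilde u^\alpha\in U$, and polynomials $c_\alpha$ such that, on every $U$-module,
$$Q(L_0^U)=\sum_\alpha\sum_{k\ge1}c_\alpha(L_0^U,k)\,u^\alpha[-k]\,\tilde u^\alpha[k].$$

Indeed, Zhu's algebra of $U$ is finite-dimensional [Z]. So some monic polynomial in $\omega^U$, for Zhu's product $*$, is a sum of elements $a\circ b$. Take zero modes and use these two cases of the Jacobi identity:
$$(a*b)[0]=a[0]b[0]+\sum_{k\ge1}(a[-k]b[k]+b[-k]a[k]),$$
$$(a\circ b)[0]=\sum_{k\ge1}k\,(a[-k]b[k]-b[-k]a[k]).$$
Fix $\lambda_*$ such that $|Q(\lambda)|\ge1$ for real $\lambda>\lambda_*$.

**(U2)** By the spanning theorem [M1, Lemma 2.4], $U$ has a finite set of homogeneous strong generators such that the following holds for large $d_0$. Each $U_i$ is generated from its vectors of degree at most $d_0$ by the modes $a_{(-l)}$, $l\ge1$, of these generators. Moreover, all vectors of degree greater than $d_0$ lie in $U_{(-2)}U_i$.

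Fix such a $d_0$ with $\Delta_i+d_0\ge\lambda_*$ for all $i$. Let $H_i$ be a homogeneous basis of the part of $U_i$ of degree at most $d_0$, with $\mathbf 1\in H_0$.

**(U3)** For $h,h'\in H_i$ there is a homogeneous finite sum $E_{h'h}$ of modes of $U$ that sends $h$ to $h'$ and kills every other element of $\bigsqcup_jH_j$. This follows from Jacobson density and [LL, Proposition 4.5.6], which says that the submodule generated by a vector $b$ is the span of the vectors $u_{(r)}b$.

### 2.2. The decomposition of $A$

We have $A=\bigoplus_iU_i\otimes W_i$, where $W_i=\operatorname{Hom}_U(U_i,A)$ is a $V$-module and $W_0=V$. The eigenspaces $A^t$ of $L_0^V$ are objects of $\mathcal C$. The eigenvalues $t$ lie in $\frac1D\mathbb Z$ and are bounded below. Write $\mathrm{pr}_t$ for the projection to $A^t$.

Let $P:A\to\mathbf 1\otimes V=V$ be the projection that kills all other degrees of all the $U_i$. It commutes with the modes of $V$.

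### 2.3. Conformal blocks for $U$

Let $M_1,\dots,M_k,N\in\mathcal C$. A *block* at distinct points $z_1,\dots,z_k\in\mathbb C$ is a linear map $\beta:\bigotimes M_j\to\overline N$ satisfying the Ward identities for $U$. In particular,
$$
\begin{aligned}
\beta(\dots a_{(-l)}u_j\dots)={}&a_+^{[l]}(z_j)\,\beta(u_1,\dots,u_k)\\
&-\sum_{i\ne j}\sum_{r\ge0}\binom{-l}{r}(z_i-z_j)^{-l-r}\beta(\dots a_{(r)}u_i\dots).
\end{aligned}\tag{2.1}
$$
The same identity holds for $G_z$ and all $a\in A$.

We use the standard genus-zero theory for strongly rational $U$ [H1, NT, DGT, G], in the following form.

**(B1)** Blocks form a vector bundle with a flat connection. Flat sections satisfy $\partial_{z_j}\beta(u)=\beta(\dots L^U_{-1}u_j\dots)$.

**(B2)** On the universal cover of configuration space, based at real points $z_1>\dots>z_k$, there is a natural isomorphism $\psi\mapsto\beta_\psi$ from $\operatorname{Hom}_{\mathcal C}(M_1\boxtimes\dots\boxtimes M_k,N)$ onto the space of flat sections. Inserting $\mathbf 1\in U$ corresponds to the unit constraint. For $k=2$ we have $\beta_\psi(\varepsilon,0)=\psi\circ\mathcal Y(\cdot,\varepsilon)$, where $\mathcal Y$ is the tensor product intertwining operator. The coefficients of $\mathcal Y$ span $M_1\boxtimes M_2$.

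**(B3)** Divide the points into consecutive clusters, with $z_j=c_a+s\zeta_j$ in cluster $a$. Let $g_a$ be a morphism out of the tensor product of the modules in cluster $a$. For small $s\neq0$,
$$\beta_{\psi\circ(\boxtimes_a g_a)}(z)=\beta_\psi(c)\circ\bigotimes_a\beta_{g_a}(s\zeta^{(a)}).$$
Each matrix coefficient on the right is a convergent Laurent series in $s^{1/D}$ with finite principal part. The identity holds for real ordered points, and persists under any continuation that keeps the clusters small.

Fix an isotopy bending a real interval onto the arc $\{e^{i\vartheta}:0<\vartheta\le2\pi\}$. It determines branches at the *ordered configurations* $z_j=e^{i\vartheta_j}$, where $0<\vartheta_1<\dots<\vartheta_k\le2\pi$.

## 3. Reduction to one finiteness statement

Sections 4–8 prove the following.

**Theorem 3.1.** *Let $\mathfrak a\subseteq V_{>0}$ be a graded subspace. If $R_A/\mathfrak aR_A$ is finite-dimensional, so is $R_V/\mathfrak aR_V$.*

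We first deduce the main results from it.

**Lemma 3.2.** *A character $\chi$ of $R_A$ is determined by its restriction to $V$.*

*Proof.* View $\chi$ as a functional on $A$. Then $\chi\circ a_{(-1)}=\chi(a)\chi$, and $\chi\circ b_{(r)}=0$ for $r\le-2$. The commutator formula gives
$$\chi\circ b_{(r)}\circ(a_{(-1)}-\chi(a))=\sum_{j\ge0}\binom rj\,\chi\circ(b_{(j)}a)_{(r-1-j)}.$$
By induction on $r$, each $\chi\circ b_{(r)}$ is killed by a power of $a_{(-1)}-\chi(a)$, acting on the right.

By (U2), $\chi$ vanishes on $u\otimes W_i$ whenever $\deg u>d_0$. Hence $\chi\circ P=\chi\circ E_{\mathbf 1\mathbf 1}$. So the nonzero functional $\chi\circ P$ is a generalized eigenvector of $a_{(-1)}$ with eigenvalue $\chi(a)$. This functional depends only on $\chi|_V$. ∎

*Proof of Theorem 1.1.* Simplicity is proved in Proposition 4.3.

By Lemma 3.2, the ideal $V_{>0}R_A$ vanishes only at the origin of $X_A$. Since $R_A$ is Noetherian, $R_A/\mathfrak aR_A$ is finite-dimensional for some finite-dimensional graded $\mathfrak a\subseteq V_{>0}$. By Theorem 3.1 and the graded Nakayama lemma, both $R_A$ and $R_V$ are finite over $\operatorname{Sym}\mathfrak a$. Thus $V$ is strongly finitely generated and $X_A\to X_V$ is finite. The map is injective by Lemma 3.2.

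Suppose $x\in X_V$ is not in the image. The image is a cone, so the curve $Z=\mathbb C^\times x\cup\{0\}$ meets it only at $0$. Let $\mathfrak a$ be the preimage in $V$ of the ideal of $Z$. Then $R_A/\mathfrak aR_A$ is finite-dimensional, but $R_V/\mathfrak aR_V=\mathbb C[Z]$ is not. This contradicts Theorem 3.1. ∎

*Proof of Corollary 1.2.* Part 1 is immediate. For part 3, Proposition 4.3 lets us assume $U=C_A(V)$. Then part 1 and [McR, Main Theorem 5] apply.

For part 2, recall that an affine Poisson variety has finitely many leaves exactly when each irreducible closed Poisson subvariety is generically symplectic. A finite bijection in characteristic zero is birational on every irreducible closed subvariety. So if $V$ is quasi-lisse, then $A$ is.

Conversely, let $A$ be quasi-lisse. Let $Z\subseteq X_V$ be an irreducible closed Poisson subvariety, with reduced preimage $Z'$. A dense open subset of $Z'$ lies in one leaf and maps isomorphically to an open subset of $Z$. The Hamiltonian field of any $g\in R_V$ is tangent to $Z'$. At a general point of $Z'$, this field is nonzero whenever $dg|_{TZ'}\ne0$, because the leaf is symplectic. Hence $Z$ is generically symplectic. ∎

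## 4. Coset correlation functions

A *field of weight $r$* is a morphism $w:M\to A^r$ in $\mathcal C$. Fields with $M=U$ are the vectors of $V_r$. For fields $w_j:M_j\to A^{r_j}$, the map
$$(u_1,\dots,u_k)\mapsto \mathrm{pr}_t\,G_z(w_1u_1,\dots,w_ku_k)$$
is a block at $z$. By (B2) it equals $\beta_\psi(z)$ for a unique morphism
$$\psi=:\langle w_1,\dots,w_k\rangle_t(z)\in\operatorname{Hom}_{\mathcal C}(M_1\boxtimes\dots\boxtimes M_k,A^t).$$

This function of $z$ is holomorphic on the universal cover and natural in the $M_j$. Since $L_0=L_0^U+L_0^V$, it is homogeneous of degree $t-\sum r_j$. Put $w*_tw'=\langle w,w'\rangle_t(1,0)$. If $w,w'$ have weights $r,r'$, then
$$\mathrm{pr}_t\,Y(wu,\varepsilon)w'u'=\varepsilon^{t-r-r'}(w*_tw')\big(\mathcal Y(u,\varepsilon)u'\big).\tag{4.1}$$

**Lemma 4.1.** *For $q$ clusters as in (B3),*
$$\langle w_1,\dots,w_k\rangle_t(z)=\sum_{t_1,\dots,t_q}s^{\sum t_a-\sum r_j}\Big\langle\langle w^{(1)}\rangle_{t_1}(\zeta^{(1)}),\dots,\langle w^{(q)}\rangle_{t_q}(\zeta^{(q)})\Big\rangle_t(c),$$
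*as a convergent Laurent series in $s^{1/D}$. Here $w^{(a)}$ lists the fields in cluster $a$.*

*Proof.* By associativity in $A$, the expansion of $G_z$ at $s=0$ is $G_c(G_{s\zeta^{(1)}},\dots,G_{s\zeta^{(q)}})$. Insert $\sum_{t_a}\mathrm{pr}_{t_a}$ after each inner factor and apply (B3).

Choose a basis $\psi_b$ of the Hom space. The preceding computation shows that the formal coordinates of the right side satisfy
$$\sum_bf_b\,\beta_{\psi_b}(z)(u)=\mathrm{pr}_t\,G_z(w_1u_1,\dots,w_ku_k)\qquad\text{for all }u.$$
The coordinates of the left side satisfy the same equations by definition. The system has full column rank, and its coefficients are convergent Laurent series in $s^{1/D}$. Cramer's rule gives both convergence and equality. ∎

We use the main theorem of Coulembier, Stroiński and Zorman [CSZ]: an algebra in a finite tensor category with no nonzero nilpotent ideal is exact. In a fusion category, this means that its module category is semisimple.

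**Proposition 4.2.** *Each $W_i$ is a semisimple $V$-module.*

*Proof.* Fix $t_0$. Let $M=\bigoplus_{t\le t_0}A^t\in\mathcal C$, with internal endomorphism algebra $\mathcal E=M\boxtimes M^*$. Write $\iota_t$ for the identity of $A^t$. For a field $w:X\to A^r$ and $t,t'\le t_0$, the morphism $w*_{t'}\iota_t:X\boxtimes A^t\to A^{t'}$ defines a morphism $\rho_{t't}(w):X\to\mathcal E$. Let $\mathcal D\subseteq\mathcal E$ be the sum of their images. It contains the unit $\sum_t\rho_{tt}(\mathbf 1)$.

*$\mathcal D$ is a subalgebra.* Apply Lemma 4.1 to $\langle w,w',\iota_t\rangle_{t''}(z_1,z_2,0)$. Its expansion at $z_1=z_2$ has coefficients $(w*_qw')*_{t''}\iota_t$. By analytic continuation, all its values lie in their span. So the coefficients $w*_{t''}(w'*_{t'}\iota_t)$ of its expansion at $z_2=0$ lie in that span too. These are the products $\rho_{t''t'}(w)\rho_{t't}(w')$.

*$M$ is a simple $\mathcal D$-module.* A nonzero submodule is graded by $t$, so it contains some $0\ne b\in A^t$. Since $A$ is simple, the vectors $a_{(r)}b$ span $A$. By (4.1), the submodule contains $A^{t'}$ for all $t'\le t_0$.

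A nilpotent ideal of $\mathcal D$ kills this faithful simple module, and is therefore zero. By [CSZ], the algebra $\operatorname{Hom}_{\mathcal C}(U,\mathcal D)$ of endomorphisms of the regular $\mathcal D$-module is semisimple. Since $\mathcal C$ is semisimple, this algebra is spanned by the $\rho_{t't}(v)$ with $v\in V$. These are the modes of $V$, truncated to $M$.

Now let $W\subseteq W_i$ be a $V$-submodule. For each $t_0$, consider the projections $W_i^{\le t_0}\to W^{\le t_0}$ that commute with all truncated modes. They form a nonempty finite-dimensional affine space. An inverse limit of such spaces is nonempty, and an element of the limit is a $V$-linear projection onto $W$. ∎

**Proposition 4.3.** *$V$ is simple, and $\widetilde U=C_A(V)$ is strongly rational with $C_A(\widetilde U)=V$.*

*Proof.* The module $V$ is semisimple with endomorphism ring $\mathbb C$, so it is simple. Its isotypic component in $A$ is $\widetilde U\otimes V$. Hence there is a $\widetilde U$-linear projection $P':A\to\widetilde U\otimes\mathbf 1$.

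Let $b\ne0$ be a homogeneous element of an ideal of $\widetilde U$. Simplicity of $A$ and skew-symmetry in weight zero give a finite sum $\mathbf 1=\sum_\alpha b_{(r_\alpha)}a^\alpha$ with $a^\alpha\in A$. Applying $P'$ shows that the ideal contains $\mathbf 1$.

Thus $\widetilde U$ is a simple conformal extension of $U$ of CFT type. Every such extension of a strongly rational VOA is strongly rational [CMSY]. The equality $C_A(\widetilde U)=V$ is formal. ∎

**From now on we replace $U$ by $\widetilde U$**, so that $U=C_A(V)$. Then no $W_i$ with $i\ne0$ contains a copy of $V$.

**Lemma 4.4 (cutting).** *Let $N$ be a simple $U$-module occurring in $A$. Then $N^*$ occurs in $A$. Every morphism $e:N^*\boxtimes N\to U\subseteq A^0$ is a finite sum*
$$e=\sum_\alpha y^\alpha*_0\tilde y^\alpha,$$
*where $y^\alpha$ and $\tilde y^\alpha$ are fields on $N^*$ and $N$ respectively.*

*Proof.* Take a nonzero field $\tilde y$ on $N$. By simplicity of $A$ and (4.1), there is a field $y$ on some simple module such that $y*_0\tilde y$ has a nonzero component in $U$. That module must be $N^*$.

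We may assume $e\ne0$. The span $J$ of all $y*_t\tilde y$ is a $V$-submodule of $\operatorname{Hom}_U(N^*\boxtimes N,A)$, by (4.1) and the commutator formula. This Hom space is the direct sum of $V\circ e$ and copies of modules $W_i$ with $i\ne0$. By Proposition 4.2 it is semisimple, and $V\circ e$ is a simple isotypic component. Since $J$ projects nontrivially to this component, it contains it. Now take the part of weight zero. ∎

## 5. Norms

Let $(B,M,H)$ be either $(A,A,\{\mathbf 1\})$ or $(U,U_i,H_i)$. Fix a finite set $S$ of homogeneous strong generators of $B$ of positive weight, chosen as in (U2) when $B=U$. The letter $C$ denotes constants that depend only on $A$, $U$, $\mathfrak a$ and our fixed choices.

A *word* is an element
$$\xi=a^1_+(x_1)\cdots a^k_+(x_k)h\in\overline M,\qquad a^i\in S,\quad |x_i|\le1,\quad h\in H.$$
Its *length* is $p(\xi)=\sum|a^i|+\deg h$. Given $\Theta\ge1$, define a norm on the degree $d$ part of $M$ by
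$$\|u\|=\inf\Big\{\sum|c_\xi|\,\Theta^{p(\xi)}:\ u=\sum c_\xi\,\pi_d\xi\Big\}.$$
A fixed vector of degree $d$ has norm $O(\Theta^d)$.

Each $\pi_d\xi$ is an average, with phases, of the words obtained by rotating all the $x_i$ together. Hence, for homogeneous $u$ and $|x_i|\le1$,
$$\|\pi_d(a^1_+(x_1)\cdots a^k_+(x_k)u)\|\le\Theta^{\sum|a^i|}\|u\|.\tag{5.1}$$
In particular, $\|a_{(-l)}u\|\le\Theta^{|a|}\|u\|$ for $a\in S$ and $l\ge1$.

**Lemma 5.1.** *There is $C_0$ such that the following hold for all integers $\nu\ge2$, all $\Theta\ge\nu^{C_0}$, and all homogeneous $u\in M$.*

*(a) If $a\in S$ and $\deg u+|a|\le\nu$, then $\|a_{(r)}u\|\le\Theta^{|a|}\|u\|$.*

*(b) For homogeneous $v\in B$ there is $C(v)$, independent of $\nu$ and $\Theta$, such that*
$$\|v_{(r)}u\|\le\nu^{C(v)}\Theta^{|v|}\|u\|$$
*whenever $\deg u+|v|\le\nu$ and $\deg(v_{(r)}u)\le\nu$.*

*Proof.* For $e\le\nu$, let $(a_e)$ be statement (a) restricted to $\deg u+|a|\le e$.

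First we show that $(a_e)$ implies (b) for $\deg u+|v|\le e$, with $C(v)$ independent of $e$ and $C_0$. Write $v$ as a combination of monomials $a^1_{(-l_1)}\cdots a^k_{(-l_k)}\mathbf 1$. Each has $\sum|a^i|\le|v|$. The normally ordered product formula expresses $v_{(r)}u$ through products of modes of the $a^i$, with the modes of nonnegative index acting first. In a nonzero term all indices lie in $[-\nu,\nu]$, so the coefficients have total absolute value at most $\nu^{C(v)}$. A mode of $a$ with nonnegative index raises degree by less than $|a|$. Thus $(a_e)$ applies to each such mode in turn, and (5.1) applies to the others.

Now we prove $(a_e)$ by induction on $e$. We may assume $0\le r\le\nu$ and $u=\pi_d\xi$, and it suffices to obtain the bound $\Theta^{p(\xi)+|a|}$. Commute $a_{(r)}$ through $\xi$, using
$$[a_{(r)},a^i_{(-l)}]=\sum_{j\ge0}\binom rj(a_{(j)}a^i)_{(r-l-j)}.$$
Only finitely many vectors $v=a_{(j)}a^i$ occur, and $|v|\le|a|+|a^i|-1$. Each acts on components $u'$ of the tail of $\xi$ with $\deg u'+|v|\le e-1$, so (b) is available.

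The last term contains $a_{(r)}h$. This is one of finitely many vectors, and its degree is at most $\deg h+|a|-1$. Applying (5.1) to the letters on the left, we obtain
$$\|a_{(r)}u\|\le\nu^C\Theta^{p(\xi)+|a|-1},$$
with $C$ independent of $C_0$. Take $C_0\ge C$. ∎

For a block $\beta$ with values in $\overline U$, let $\hat\beta$ be its coefficient of $\mathbf 1$.

**Lemma 5.2.** *Let $\Theta\ge\nu^{C_0}$. Take $k\le\nu$ points at mutual distance at least $1/\nu$, and homogeneous vectors $u_j$ of total degree $d\le\nu$. There is an absolute constant $C_2$ such that the following hold.*

*(a) If $u_j\in A$, $|z_j|\le R$ with $R\ge1$, and $e\le\nu$, then*
$$\|\pi_eG_z(u_1,\dots,u_k)\|\le R^e\,\nu^{C_2d}\prod\|u_j\|.$$

*(b) If $\beta$ is a block on simple $U$-modules with values in $\overline U$, then*
$$|\hat\beta(u_1,\dots,u_k)|\le\nu^{C_2d}\,|\beta|_*\prod\|u_j\|,$$
*where $|\beta|_*=\max|\hat\beta(h_1,\dots,h_k)|\,(\nu^{C_2}\Theta)^{-\sum\deg h_j}$ and the $h_j$ range over the bases $H_{i_j}$.*

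*Proof.* Induct on $d$. By multilinearity we may take $u_j=\pi_{d_j}\xi_j$ and replace $\|u_j\|$ by $\Theta^{p(\xi_j)}$. The claim is clear if no word contains a letter.

Otherwise some $u_j$ equals $\sum_{l\ge1}x^{l-1}a_{(-l)}u^{(l)}$, with $|x|\le 1$ and $\|u^{(l)}\|\le\Theta^{p(\xi_j)-|a|}$. Apply (2.1). The term indexed by $(l,i,r)$ has total degree $d-l-r$ and coefficient at most $(2\nu)^{l+r}$. By Lemma 5.1(a) and induction, these terms contribute at most
$$\nu\sum_{l\ge1,\ r\ge0}(2\nu^{1-C_2})^{l+r}$$
times the claimed bound. This factor is at most $1/2$ for large $C_2$.

In case (b), the first term of (2.1) has no vacuum component. In case (a), use
$$a_+^{[l]}(z_j)=\sum_{r\ge0}\binom{l+r-1}{r}z_j^r\,a_{(-l-r)}.$$
Only $l+r\le\nu$ contributes, and these binomial coefficients sum to at most $\nu^l$. The $r$-th term acts on a component of weight at most $e-r$, with inputs of total degree at most $d-l$. So these terms contribute at most $\sum_{l\ge1}\nu^{(1-C_2)l}\le1/2$ times the bound. ∎

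## 6. Detecting a functional with few fields of small weight

Assume the hypothesis of Theorem 3.1. Let $n$ be large, and suppose that $0\ne\varphi\in V_n^*$ kills $C_2(V)+\mathfrak a_{(-1)}V$. Our goal is a contradiction.

Put $\Phi=\varphi\circ P\in A_n^*$, extended by zero in other weights. Then
$$\Phi(v_{(-l)}A)=0\qquad(v\in\mathfrak a,\ l\ge1).\tag{6.1}$$
We use the norms with $\nu=2n$ and $\Theta=n^{C_1}$, where $C_1\ge 2C_0$ is fixed in Proposition 6.2. The dual norm is
$$\|\Phi\|=\max_\xi|\Phi(\xi)|\,\Theta^{-p(\xi)}>0.$$

Set
$$m=\lceil\log^2n\rceil,\qquad z_j=e^{2\pi ij/m}\quad(1\le j\le m).$$
Write $X\lesssim Y$ if $X\le e^{o(n)}Y$, uniformly in all choices. Note that $n^{Cn/m}$ and $\exp(m^C)$ are both $\lesssim1$.

**Lemma 6.1.** *Let $f$ be a polynomial of degree at most $n$ in $K\ge25N\sqrt n$ variables, where $n\ge2$. Suppose its maximum modulus on the closed unit polydisc is $1$. Then $|f|\ge1/2$ at some point of the polydisc with $N$ equal coordinates.*

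*Proof.* We may assume $f(x)=1$ at a point with all $|x_j|=1$. By maximality, the numbers $\alpha_j=x_j\partial_jf(x)$ are real and nonnegative. Bernstein's inequality for $\lambda\mapsto f(\lambda x)$ gives $\sum\alpha_j\le n$. So at least $K/2$ indices have $\alpha_j\le2n/K$. Among these, some set $J$ of $N$ indices has all its $x_j$ on one arc of length at most $\delta=8\pi N/K<1$.

Take $x_0$ on that arc and put $c=(1-\delta)x_0$. For $j\in J$, let $\psi_j$ be the automorphism of the disc with $\psi_j(0)=c$ and $\psi_j(1)=x_j$. Then
$$|\psi_j'(1)|=\frac{|x_j-c|^2}{1-|c|^2}\le4\delta.$$

Let $g(t)$ be obtained from $f(x)$ by replacing $x_j$ with $\psi_j(t)$ for $j\in J$. Then $|g|\le1$ on the disc and $g(1)=1$. Julia's boundary form of the Schwarz lemma gives
$$\frac{1-|g(0)|}{1+|g(0)|}\le|g'(1)|\le N\cdot\frac{2n}K\cdot4\delta=\frac{64\pi N^2n}{K^2}\le\frac13.$$
Hence $|g(0)|\ge1/2$. ∎

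**Proposition 6.2.** *If $C_1$ is large enough, a word attaining $\|\Phi\|$ has length at most $C\sqrt n$.*

*Proof.* Since $R_A/\mathfrak aR_A$ is finite-dimensional, there is $N$ such that every generator $a$ of $A$ satisfies a homogeneous relation
$$a_{(-1)}^N\mathbf 1=\sum b_{(-2)}b'+\sum v_{(-1)}b'',\qquad v\in\mathfrak a.$$
Applying $e^{cL_{-1}}$ gives
$$a_+(c)^N\mathbf 1=\sum\partial b_+(c)\,b'_+(c)\mathbf 1+\sum v_+(c)\,b''_+(c)\mathbf 1.\tag{6.2}$$

Let a word of length $p\le n$ attain $\|\Phi\|$. Suppose that a generator $a$ occurs in it at least $25N\sqrt n$ times. Lemma 6.1 gives a word $\xi'$ of length $p$ that contains $N$ letters $a_+(c)$ and satisfies
$$|\Phi(\xi')|\ge\tfrac12\Theta^p\|\Phi\|.$$

Call a term *negligible* if its weight $n$ component has norm at most $n^C\Theta^{p-1}$, with $C$ independent of $C_1$. The commutator of modes of two fixed vectors $b,b'$ is a combination of modes of vectors of weight less than $|b|+|b'|$, with polynomial coefficients. So by Lemma 5.1(b) and (5.1), exchanging two adjacent factors produces a negligible error.

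Move the $N$ letters $a_+(c)$ to the right end of $\xi'$ and apply (6.2). The first sum is negligible, because $|b|+|b'|=N|a|-1$. In the second sum, move $v_+(c)$ to the left end, where $\Phi$ kills it by (6.1).

We have made $O(n)$ exchanges, so $|\Phi(\xi')|\le n^C\Theta^{p-1}\|\Phi\|$. This is impossible for $C_1>C+1$. ∎

From now on $C_1$ is fixed, and other constants may depend on it.

**Lemma 6.3.** *Let $f$ be a polynomial of degree at most $n$ in $k$ variables. Suppose its Taylor coefficients of total order at most $n/m$, at all points of $\{z_1,\dots,z_m\}^k$, have modulus at most $T$. Then $|f|\le(12m)^k12^{n/m}\,T$ on the unit polydisc.*

*Proof.* Write
$$f=\sum f_{q,r}\prod_ix_i^{r_i}(x_i^m-1)^{q_i},\qquad 0\le r_i<m,\quad|q|\le n/m.$$
The coefficient $f_{q,r}$ is the sum of the iterated residues of
$$f\prod_ix_i^{m-1-r_i}(x_i^m-1)^{-q_i-1}$$
at the points of the grid, as one checks by expanding at infinity. These residues involve only Taylor coefficients of order at most $|q|$.

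On the circle $|x-z_j|=1/(2m)$ we have $|x|^m\le2$ and $|x^m-1|\ge1/3$. So the $i$-th variable contributes a factor of at most
$$m\sum_{t\ge0}(2m)^{-t-1}\cdot2\cdot3^{q_i+1}\le6\cdot3^{q_i}.$$
Thus $|f_{q,r}|\le6^k3^{n/m}T$. There are at most $m^k2^{k+n/m}$ pairs $(q,r)$, and each basis polynomial is bounded by $2^{n/m}$ on the polydisc. ∎

For a field $w\in W_i$ of weight $r$, put $\deg w=r+\Delta_i\ge0$ and $\|w\|=\max_{h\in H_i}\|wh\|$.

**Lemma 6.4.** *Every $b\in A_d$ with $d\le n/2$ is a finite sum $\sum w_\alpha u_\alpha$, where each $w_\alpha$ is a field on a simple module, $\deg w_\alpha+\deg u_\alpha=d$, and*
$$\sum\|w_\alpha\|\,\|u_\alpha\|\le n^{C(d+1)}\|b\|.$$

*Proof.* By Lemma 5.1(b), $L_0^U$ has norm at most $n^C$ on $A_d$. It has at most $C(d+1)$ eigenvalues there, at mutual distance at least $1/D$. By Lagrange interpolation, its spectral projections have norm at most $n^{C(d+1)}$. So we may assume $L_0^Ub=\lambda b$.

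If $\lambda\le\lambda_*$, then $b=\sum_hw_hh$ with $h\in\bigsqcup H_i$, and $w_hh'=E_{h'h}b$. Hence $\|w_h\|\,\|h\|\le n^C\|b\|$.

If $\lambda>\lambda_*$, then (U1) gives
$$b=Q(\lambda)^{-1}\sum_{\alpha}\sum_{k\ge1}c_\alpha(\lambda,k)\,u^\alpha[-k]\,\big(\tilde u^\alpha[k]b\big).$$
Each $\tilde u^\alpha[k]b$ is an eigenvector of $L_0^U$ in $A_{d-k}$. Decompose it inductively, and use $u^\alpha[-k]\,wu=w(u^\alpha[-k]u)$. Each step costs $n^C$ by Lemma 5.1(b), and there are at most $d$ steps. ∎

Let $\hat\varphi:A^n\to U$ be $\mathrm{id}\otimes\varphi$ on $U\otimes V_n$, and zero on the other isotypic components. Then $\Phi$ is the coefficient of $\mathbf 1$ in $\hat\varphi\circ\mathrm{pr}_n$.

**Proposition 6.5.** *There are fields $w_j$ on simple modules $M_j=U_{i_j}$, and vectors $h_j\in H_{i_j}$, for $1\le j\le m$, such that $\|w_j\|=1$, $\sum\deg w_j\le2n/m$, and*
$$\|\Phi\|\lesssim|\Phi(G_z(w_1h_1,\dots,w_mh_m))|.$$

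*Proof.* Take a word attaining $\|\Phi\|$. It has $k$ letters and length $p$, with $k\le p\le C\sqrt n\le n/m$. Apply Lemma 6.3 to the polynomial $\Phi(a^1_+(x_1)\cdots a^k_+(x_k)\mathbf 1)$. This gives
$$\|\Phi\|\lesssim\big|\Phi\big((a^1)_+^{[l_1]}(z_{j_1})\cdots(a^k)_+^{[l_k]}(z_{j_k})\mathbf 1\big)\big|\qquad\text{with}\quad\sum(l_i-1)\le n/m.$$

Start from $\mathbf 1=G_z(\mathbf 1,\dots,\mathbf 1)$ and use (2.1) to absorb these $k$ operators into $G_z$, one at a time. We obtain at most $(mn)^k$ terms $G_z(b_1,\dots,b_m)$.

In each term the total weight is at most $p+n/m\le2n/m$, and $\prod\|b_j\|\le\Theta^p$ by Lemma 5.1(a). Since weights are nonnegative, the indices $r$ used in (2.1) sum to at most $2n/m$. So do the $l_i$. Hence all coefficients are at most $n^{Cn/m}$. After rescaling,
$$\|\Phi\|\lesssim|\Phi(G_z(b_1,\dots,b_m))|$$
for some homogeneous $b_j$ of norm $1$ and total weight at most $2n/m$.

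Decompose each $b_j$ by Lemma 6.4. Then apply Lemma 5.2(b) to the blocks $u\mapsto\hat\varphi\,\mathrm{pr}_nG_z(w_1u_1,\dots,w_mu_m)$. Both steps lose only $n^{Cn/m}$. ∎

## 7. Transport of $U$-blocks

In this section there are $k\le3m$ points, each carrying a simple module. Call a path of configurations *tame* if the points stay at mutual distance at least $m^{-3}$ and their paths have total length at most $m^3$. Any ordered configuration with mutual distances at least $m^{-2}$ is joined to the ordered $k$-th roots of unity by a tame path, obtained by interpolating the angles linearly.

For a morphism $\psi:M_1\boxtimes\dots\boxtimes M_k\to U$, put
$$|\psi|_z=\max_{h_j\in H_{i_j}}|\hat\beta_\psi(z)(h_1,\dots,h_k)|.$$
Let $|\psi|$ be its value at the ordered $k$-th roots of unity.

**Lemma 7.1.** *(a) Along a tame path, $|\psi|_z$ changes by a factor of at most $\exp(m^C)$.*

*(b) For a fixed morphism $g:N\to N'\boxtimes N''$, with $N,N',N''$ simple,*
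$$|\psi\circ(1\boxtimes g\boxtimes1)|\le\exp(m^C)\,|\psi|.$$

*Proof.* In this proof we use the norms on $U$-modules with $\nu=m^3$ and $\Theta=\nu^{C_0}$.

(a) We have $\|L_{-1}^Uh\|\le C\Theta^{\deg h+1}$. So (B1) and Lemma 5.2(b) give
$$|\partial_{z_j}\beta_\psi|_*\le C\nu^{C_2}\Theta\,|\beta_\psi|_*.$$
Apply Grönwall's inequality, and note that $|\beta_\psi|_*$ and $|\psi|_z$ differ by a factor of at most $m^{Cm}$.

(b) For each basis vector $h$ of $N$ from (U2), write $g(h)$ as a finite sum of coefficients of series $\mathcal Y(u',\varepsilon)u''$. Only finitely many vectors and exponents are needed. Let $c$ be the point carrying $N$.

By (B3), the values to be bounded are sums of the corresponding coefficients of $\hat\beta_\psi(\dots u',u''\dots)$, where $u'$ is at $c+\varepsilon$ and $u''$ is at $c$. Extract each coefficient by integrating $D$ times around $|\varepsilon|=m^{-2}$. Bound the integrand by Lemma 5.2(b) and part (a). ∎

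## 8. Proof of Theorem 3.1

Keep $\varphi$, $\Phi$, $m$ and $z$ as in Section 6, and take the fields $w_j$ from Proposition 6.5. Put
$$F=\hat\varphi\circ\langle w_1,\dots,w_m\rangle_n(z):M_1\boxtimes\dots\boxtimes M_m\to U.$$
Proposition 6.5 says that
$$\|\Phi\|\lesssim|F|.\tag{8.1}$$

### Step 1. A family of configurations

Write $\mathbf e(\tau)=e^{2\pi i\tau/m}$, so that $z_j=\mathbf e(j)$. For $1\le j<m$, $s\in\mathbb C$ and $\theta_j\in[0,2\pi D]$, put
$$\sigma_j=\tfrac12e^{s(i\theta_j-1)},\qquad\tau_j=j+\tfrac12-\sigma_j,\qquad\tilde\tau_j=j+\tfrac12+(1-s)\sigma_j.$$
Let $Z(s,\theta)$ be the image under $\mathbf e$ of
$$(1,\tau_1,\tilde\tau_1,2,\tau_2,\tilde\tau_2,\dots,\tilde\tau_{m-1},m).$$
For $\theta=0$ and $0<s\le1$ this is an ordered configuration. That fixes all branches.

For real $0<s\le1$ and any $\theta$, the numbers $\tau_j$ and $\tilde\tau_j$ are distinct and lie in the open disc of radius $\frac12$ about $j+\frac12$. At $s=0$ the only coincidences are $\tilde\tau_{j-1}=j=\tau_j$, and
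$$\tau_j-j=\tfrac s2(1-i\theta_j)+O(s^2),\qquad\tilde\tau_{j-1}-j=-\tfrac s2(2-i\theta_{j-1})+O(s^2).$$
These two leading coefficients are nonzero and distinct.

Each possible collision involves at most two of the $\theta_j$. So by compactness there are $\rho,c>0$, **independent of $m$**, with the following property. Let
$$\Omega=\{s:\operatorname{dist}(s,[0,1])<\rho\}.$$
For $s$ in a neighbourhood of $\overline\Omega$ and all $\theta$, the points of $Z(s,\theta)$ have mutual distance at least $c|s|/m$ and modulus at most $e^{4/m}$.

The configurations $Z(1,\theta)$, and $Z(s,\theta)$ for $s\in\partial\Omega$, are reached from the roots of unity by tame paths. First go to $Z(1,0)$, then vary $\theta$, and then move $s$ to $1+\rho$ and along $\partial\Omega$.

### Step 2. The cutting formula

For $1\le j<m$, let $e_j:N_j^*\boxtimes N_j\to U$ be a morphism from a fixed finite list, where $N_j$ is simple and occurs in $A$. Fix its decomposition from Lemma 4.4. A multi-index $\alpha$ selects one pair $y_j,\tilde y_j$ for each $j$; there are at most $C^m$ choices. Let $r_j$ be the sum of the weights of $y_j$ and $\tilde y_j$, and put
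$$\Gamma_t^\alpha(s,\theta)=\langle w_1,y_1,\tilde y_1,w_2,\dots,y_{m-1},\tilde y_{m-1},w_m\rangle_t(Z(s,\theta)).$$

At $s=1$ the point carrying $\tilde y_j$ is fixed. The difference $\varepsilon_j=\mathbf e(\tau_j)-\mathbf e(\tilde\tau_j)$ winds $D$ times around $0$ as $\theta_j$ runs over $[0,2\pi D]$. By Lemma 4.1, taking the coefficient of $\varepsilon_j^{-r_j}$ replaces the pair by the field $y_j*_0\tilde y_j$. Doing this for one pair at a time, and summing over $\alpha$, gives
$$
\begin{aligned}
&\langle w_1,\dots,w_m\rangle_t(z)\circ(1\boxtimes e_1\boxtimes1\boxtimes\dots\boxtimes e_{m-1}\boxtimes1)\\
&\qquad=\sum_\alpha\int\Gamma^\alpha_t(1,\theta)\prod_j\frac{\varepsilon_j^{r_j}\,d\varepsilon_j}{2\pi iD\,\varepsilon_j}.
\end{aligned}\tag{8.2}
$$
The total mass of these measures is at most $m^{Cm}$.

Formula (8.2) holds for arbitrary fields $w_j$. Apply it with all $w_j$ replaced by the vacuum field and with $t=0$, and compose with the projection $A^0\to U$. By Lemmas 5.2(a) and 7.1(a), every integrand has $|\cdot|\lesssim1$. Therefore
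$$|e_1\boxtimes\dots\boxtimes e_{m-1}|\lesssim1.\tag{8.3}$$

### Step 3. Choosing a channel

For each triple of simple modules, fix dual bases of $\operatorname{Hom}(N'\boxtimes M,N)$ and $\operatorname{Hom}(N,N'\boxtimes M)$. A *channel* $\gamma$ consists of simple modules $N_0=U,N_1,\dots,N_m=U$, together with dual basis elements
$$p_j:N_{j-1}\boxtimes M_j\to N_j,\qquad q_j:N_j\to N_{j-1}\boxtimes M_j.$$
Composing them gives $p_\gamma:\boxtimes_jM_j\to U$ and $q_\gamma:U\to\boxtimes_jM_j$. There are at most $C^m$ channels, and
$$F=\sum_\gamma(Fq_\gamma)\,p_\gamma,\qquad Fq_\gamma\in\operatorname{End}(U)=\mathbb C.$$

Suppose some $N_j$ does not occur in $A$. Cluster the first $j$ points in Lemma 4.1. Every term factors through a morphism $M_1\boxtimes\dots\boxtimes M_j\to A^t$, so its composite with $q_\gamma$ is zero. By analytic continuation, $Fq_\gamma=0$.

Suppose instead that all the $N_j$ occur in $A$. By rigidity, $p_\gamma$ is the product of the evaluations $N_j\boxtimes N_j^*\to U$, precomposed with the mates $M_j\to N_{j-1}^*\boxtimes N_j$ of the $p_j$. Here, and below, the unit factors $N_0$ and $N_m$ are omitted. Now (8.3), applied to the modules $N_j^*$, and Lemma 7.1(b) give $|p_\gamma|\lesssim1$.

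By (8.1), we can therefore fix a channel, with all $N_j$ occurring in $A$, such that
$$\|\Phi\|\lesssim|Fq_\gamma|.$$

Let $e_j:N_j^*\boxtimes N_j\to U$ be the evaluation, and put
$$\eta_j=(q_j\boxtimes1)\circ\mathrm{coev}_{N_j}:U\to N_{j-1}\boxtimes M_j\boxtimes N_j^*.$$
The zigzag identity gives
$$q_\gamma=(1\boxtimes e_1\boxtimes1\boxtimes\dots\boxtimes e_{m-1}\boxtimes1)\circ(\eta_1\boxtimes\dots\boxtimes\eta_m).$$
By (8.2), there are $\alpha$ and $\theta$ for which the scalar function
$$f(s)=\hat\varphi\circ\Gamma^\alpha_n(s,\theta)\circ(\eta_1\boxtimes\dots\boxtimes\eta_m)$$
satisfies
$$\|\Phi\|\lesssim|f(1)|.\tag{8.4}$$

The function $f$ is holomorphic on the universal cover of $\Omega\setminus\{0\}$. Let $r$ be the total weight of its $3m-2$ fields. Then $r$ is rational and $|r|\le Cn/m$. Put $g(s)=s^rf(s)$.

### Step 4. The function $g$ has a zero of order at least $n$

We first show that, for homogeneous $v_j\in V$,
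$$\varphi(G_x(v_1,\dots,v_k))=0\qquad\text{if }\sum|v_j|<n.\tag{8.5}$$
Since $\varphi$ kills $C_2(V)$, this rational function is bounded as any one $x_j$ tends to infinity. Its polar coefficients are functions of the same kind, with fewer vectors and smaller total weight. They vanish by induction on $k$. So the function is constant. It is also homogeneous of positive degree, so it is zero.

As $s\to0$, the fields form clusters $(\tilde y_{j-1},w_j,y_j)$ at the points $z_j$. Their displacements are $s\zeta(s)$, where $\zeta$ is holomorphic. By Step 1, the entries of $\zeta(0)$ are distinct within each cluster.

Treat $\zeta$ for the moment as an independent variable near $\zeta(0)$, and apply Lemma 4.1. The composite
$$\langle\tilde y_{j-1},w_j,y_j\rangle_{t_j}(\zeta^{(j)})\circ\eta_j:U\to A^{t_j}$$
is a vector $v_{j,t_j}\in V_{t_j}$. In particular, it vanishes unless $t_j$ is a nonnegative integer. By naturality,
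$$s^rf=\sum_{t_1,\dots,t_m\in\mathbb Z_{\ge0}}s^{t_1+\dots+t_m}\,\varphi\big(G_z(v_{1,t_1},\dots,v_{m,t_m})\big).$$

By (8.5), only terms with $\sum t_j\ge n$ survive. This holds for every $\zeta$ near $\zeta(0)$. So the function is single-valued near $s=0$, and equals $s^n$ times a holomorphic function of $(s,\zeta)$.

Now substitute $\zeta=\zeta(s)$. Since $\Omega$ is simply connected, $g$ is holomorphic and single-valued on $\Omega$, with a zero of order at least $n$ at $0$.

### Step 5. The Schwarz lemma

Let $s\in\partial\Omega$, and use the branch reached by the tame path of Step 1. Apply Lemma 5.2(a) with $R=e^{4/m}$. The inputs have total weight at most $2n/m+Cm$. The vectors $w_jh$ have norm at most $1$, and each auxiliary vector has norm at most $n^C$. Hence
$$|\hat\varphi\circ\Gamma^\alpha_n(s,\theta)|_{Z(s,\theta)}\le e^{4n/m}\,n^{Cn/m}\,\|\Phi\|\lesssim\|\Phi\|.$$

Each $\eta_j$ is a composite of at most two morphisms of the type in Lemma 7.1(b), taken from a fixed finite list. So Lemma 7.1 gives $|f(s)|\lesssim\|\Phi\|$. Since $\rho\le|s|\le1+\rho$ and $|r|\le Cn/m$, we also have $|g(s)|\lesssim\|\Phi\|$ on $\partial\Omega$.

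Let $\varpi$ be a conformal map from $\Omega$ onto the unit disc with $\varpi(0)=0$, and put $\kappa=|\varpi(1)|<1$. This number does not depend on $n$. By (8.4), Step 4 and the Schwarz lemma,
$$\|\Phi\|\lesssim|g(1)|\le\kappa^n\max_{\partial\Omega}|g|\lesssim\kappa^n\|\Phi\|.$$

For large $n$ this contradicts $\|\Phi\|>0$. Hence $R_V/\mathfrak aR_V$ vanishes in all large weights. This proves Theorem 3.1, and with it Theorem 1.1 and Corollary 1.2. ∎

## References

- [ABD] T. Abe, G. Buhl, C. Dong, *Rationality, regularity, and $C_2$-cofiniteness*, Trans. Amer. Math. Soc. 356 (2004).
- [ACL] T. Arakawa, T. Creutzig, A. Linshaw, *W-algebras as coset vertex algebras*, Invent. Math. 218 (2019).
- [ALY] T. Arakawa, C. H. Lam, H. Yamada, *Zhu's algebra, $C_2$-algebra and $C_2$-cofiniteness of parafermion vertex operator algebras*, Adv. Math. 264 (2014).
- [AvEM] T. Arakawa, J. van Ekeren, A. Moreau, *Singularities of nilpotent Slodowy slices and collapsing levels of W-algebras*, arXiv:2102.13462.
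- [CKLR] T. Creutzig, S. Kanade, A. Linshaw, D. Ridout, *Schur–Weyl duality for Heisenberg cosets*, Transform. Groups 24 (2019).
- [CL] T. Creutzig, A. Linshaw, *Cosets of affine vertex algebras inside larger structures*, arXiv:1407.8512.
- [CMSY] T. Creutzig, R. McRae, K. Shimizu, H. Yadav, *Commutative algebras in Grothendieck–Verdier categories, rigidity, and vertex operator algebras*, arXiv:2409.14618.
- [CSZ] K. Coulembier, M. Stroiński, T. Zorman, *Simple algebras and exact module categories*, arXiv:2501.06629.
- [DGT] C. Damiolini, A. Gibney, N. Tarasca, *On factorization and vector bundles of conformal blocks from vertex algebras*, Ann. Sci. Éc. Norm. Supér. 57 (2024).
- [DLM] C. Dong, H. Li, G. Mason, *Modular-invariance of trace functions in orbifold theory and generalized Moonshine*, Comm. Math. Phys. 214 (2000).
- [FZ] I. Frenkel, Y. Zhu, *Vertex operator algebras associated to representations of affine and Virasoro algebras*, Duke Math. J. 66 (1992).
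- [G] B. Gui, *Convergence of sewing conformal blocks*, Commun. Contemp. Math. 26 (2024).
- [GN] M. Gaberdiel, A. Neitzke, *Rationality, quasirationality and finite W-algebras*, Comm. Math. Phys. 238 (2003).
- [H1] Y.-Z. Huang, *Differential equations and intertwining operators*, Commun. Contemp. Math. 7 (2005).
- [H2] Y.-Z. Huang, *Rigidity and modularity of vertex tensor categories*, Commun. Contemp. Math. 10 (2008).
- [Li] H. Li, *Abelianizing vertex algebras*, Comm. Math. Phys. 259 (2005).
- [Lin] X. Lin, *Rationality and $C_2$-cofiniteness of certain diagonal coset vertex operator algebras*, arXiv:2107.09400.
- [LL] J. Lepowsky, H. Li, *Introduction to Vertex Operator Algebras and Their Representations*, Birkhäuser, 2004.
- [M1] M. Miyamoto, *Modular invariance of vertex operator algebras satisfying $C_2$-cofiniteness*, Duke Math. J. 122 (2004).
- [M2] M. Miyamoto, *$C_2$-cofiniteness of cyclic-orbifold models*, Comm. Math. Phys. 335 (2015).
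- [McR] R. McRae, *On rationality for $C_2$-cofinite vertex operator algebras*, arXiv:2108.01898.
- [NT] K. Nagatomo, A. Tsuchiya, *Conformal field theories associated to regular chiral vertex operator algebras, I*, Duke Math. J. 128 (2005).
- [R] A. Riesen, *Associated varieties of finite-group orbifolds*, arXiv:2611.03611.
- [Z] Y. Zhu, *Modular invariance of characters of vertex operator algebras*, J. Amer. Math. Soc. 9 (1996).
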